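# Equilibria of Point Charges in the Flat Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maxwell claimed that the field of $n$ point charges in $\mathbb R^3$ has at most $(n-1)^2$ non-degenerate equilibria. The claim was recently found to fail for five charges, but the examples we know of have only linearly many equilibria, so the bound could still have held for large $n$.

We show that it fails for every large $n$. Charges of both signs can have $n^3/27-O(n^2)$ equilibria, positive charges can have $(\frac32-o(1))n^2$, and equal charges can have $cn^{3/2}$. For the Newtonian potential in even dimension $d\ge4$, the maximal number has order exactly $n^d$. The constructions use flat limits, in which distant charges act as an adjustable polynomial.

## Introduction

Charges $q_1,\dots,q_n$ placed at $a_1,\dots,a_n\in\mathbb R^3$ generate the potential
$$V(x)=\sum_{i=1}^n\frac{q_i}{|x-a_i|}.$$
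An *equilibrium* is a critical point of $V$. It is *non-degenerate* if the Hessian is invertible there. Maxwell [9, Art. 113] asserted that there are at most $(n-1)^2$ equilibria. Gabrielov, Novikov and Shapiro [8] stated this as a conjecture, for potentials whose equilibria are all non-degenerate, and proved a general upper bound. Their bound was improved by Zolotov [12], and then to $2^n(3n-2)^3$ by Edelsbrunner, Fillmore and Oliveira [7].

Lower bounds have lagged far behind. The examples in [7] have about $25n/7$ equilibria. Arathoon, Ball and Kvalheim [1] recently found five positive charges with 24 equilibria, and iterated their construction to obtain about $10n$. We know of no superlinear lower bound. This leaves open whether Maxwell's inequality holds for large $n$, and even whether the true growth is linear.

We approach these questions through the *flat limit*, in which a kernel is evaluated on a region much smaller than its length-scale and its translates degenerate into polynomials [3, 6]. In their study of determinantal point processes, Barthelmé, Tremblay, Usevich and Amblard [2] multiply the kernel by a power of the small parameter $\varepsilon$. The exponent decides what survives: either a space of polynomials or, at a critical exponent, a non-smooth kernel taken modulo polynomials.

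Both regimes have an electrostatic counterpart. Inside a ball of radius $\varepsilon$, distant charges act as a polynomial, which we can tune. Charges of size $\varepsilon^{k+1}$ inside the ball keep their singularities, while the distant charges erase their Taylor polynomial. For odd $k$, this produces limits of the form
$$\operatorname{Re}(y_1+iy_2)^k+\lambda\Big(\frac1{|y-e|}+\frac1{|y+e|}-\text{Taylor polynomial of degree }k\Big),\qquad e=(0,0,1).$$
For large $\lambda$ this function has at least $2k(k-1)$ equilibria, at the price of only two new charges. Moreover, the same distant charges can be used again at a smaller scale, as often as we like.

### Contributions

Let $\mathcal N(n)$, $\mathcal N_+(n)$ and $\mathcal N_1(n)$ be the largest numbers of non-degenerate equilibria of $n$ arbitrary, positive and unit charges, respectively. We prove the following.

- $\mathcal N(n)\ge n^3/27-O(n^2)$ (Corollary 3.2).
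- $\liminf \mathcal N_+(n)/n^2\ge 3/2$ (Corollary 3.3).
- $\mathcal N_1(n)\ge cn^{3/2}$ for large $n$ (Theorem 2.1).
- For the kernel $|x|^{-\alpha}$ in $\mathbb R^d$, $d\ge3$, there can be $cn^d$ equilibria. This order is optimal when $\alpha$ is an even integer (Theorem 2.2).

The closest earlier construction is that of [1], which places two small charges on the axis of an equilateral triangle and rescales near the centre. Our Theorem 4.1 makes a move of this kind at an arbitrary order $k$. The new points are that one adjustable configuration serves all scales at once, and that it can be built from few charges. The flat-limit viewpoint comes from [2], whose rescaling resembles ours, although none of its theorems is needed in the proofs.

Our results are lower bounds. For the Coulomb kernel in $\mathbb R^3$ we do not determine the exact order of growth.

### Structure of the paper

Section 1 collects notation and four lemmas. The constructions then appear from the simplest to the most involved. Section 2 uses charges at a single scale. Section 3 introduces *cores* and derives the cubic and quadratic bounds from two general theorems, which are stated in Section 4. The two longer proofs are in the appendices.

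## 1. Definitions and background

### 1.1 Configurations and their harmonic expansions

A *configuration* is a finite list of real charges at distinct points other than the origin. It is *positive* if all its charges are positive. We write $x=(x_1,x_2,z)$. Near the origin, $V=\sum_{l\ge0}[V]_l$, where $[V]_l$ belongs to the space $H_l$ of homogeneous harmonic polynomials of degree $l$. Two elements of $H_l$ play a special role:
$$Z_l(x)=|x|^lP_l(z/|x|),\qquad S_l(x)=\operatorname{Re}(x_1+ix_2)^l,$$
where $P_l$ is the Legendre polynomial.

Let $(r_i,\theta_i,\varphi_i)$ be the spherical coordinates of $a_i$, and put $L_{l,m}(\theta)=\sin^m\theta\,P_l^{(m)}(\cos\theta)$. By the addition theorem, the numbers
$$\mu_{l,m}=\sum_i q_i\,r_i^{-l-1}L_{l,|m|}(\theta_i)\,e^{-im\varphi_i},\qquad |m|\le l,\tag{1}$$
are linear coordinates of $[V]_l$, subject to $\mu_{l,-m}=\overline{\mu_{l,m}}$. The number $\mu_{l,0}$ is the coefficient of $Z_l$, and $\mu_{l,\pm l}$ correspond to $(x_1\pm ix_2)^l$. Multiplying all positions by $a>0$ and all charges by $\lambda$ multiplies $[V]_l$ by $\lambda a^{-l-1}$.

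### 1.2 Equilibria from asymptotic series

**Lemma 1.1.** *Let $\Psi_\varepsilon\to\Psi_0$ in $C^1$ near a zero $u$ of $\Psi_0$ at which $d\Psi_0$ is onto. For small $\varepsilon$, $\Psi_\varepsilon$ has a zero $u_\varepsilon\to u$ at which $d\Psi_\varepsilon$ is onto. In particular, non-degenerate critical points persist under $C^2$-small perturbations.*

*Proof.* Restrict to an affine subspace through $u$ complementary to $\ker d\Psi_0(u)$. With $A$ the restricted differential, $v\mapsto v-A^{-1}\Psi_\varepsilon(v)$ is a contraction of any sufficiently small ball about $u$, once $\varepsilon$ is small. For the last claim, apply this to gradients. ∎

It follows that the three counting functions are non-decreasing, since we may add a unit charge far away. It also makes no difference whether zero charges are allowed.

**Remark.** The derivative of $\nabla V(x)$ in $a_1$ is invertible if $q_1\neq0$. By Sard's theorem, an arbitrarily small move of $a_1$ therefore makes *all* equilibria non-degenerate (compare [10]). So our lower bounds are attained by potentials that satisfy the hypothesis of Maxwell's conjecture.

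**Lemma 1.2 (flat limit).** *Let $V_\varepsilon$ be potentials of a fixed number of bounded charges lying outside a fixed ball about the origin. Suppose that the Taylor polynomial of degree $k\ge2$ of $V_\varepsilon$ is $V_\varepsilon(0)+\varepsilon^kp(x/\varepsilon)$, for a fixed polynomial $p$. Then*
$$\varepsilon^{-k}\big(V_\varepsilon(\varepsilon y)-V_\varepsilon(0)\big)\to p(y)\quad\text{in }C^2_{\rm loc}.$$

*Proof.* The derivatives of order $i\le2$ of the Taylor remainder are $O(|x|^{k+1-i})$, uniformly in $\varepsilon$. After rescaling they are $O(\varepsilon)$ on compact sets. ∎

The same proof applies to the kernels $|x|^{-\alpha}$ in any dimension.

### 1.3 Two lemmas on polynomials

**Lemma 1.3.** *Let $j,k\ge2$ with $j\ne k$, and let $\beta,\sigma\ne0$. Then $\beta Z_j+\sigma S_k$ has $k(j-1)$ non-degenerate critical points off the $z$-axis.*

*Proof.* Use cylindrical coordinates $(\rho,\varphi,z)$ and put $\tau=z/\rho$. The function becomes
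$$G=\beta\rho^jf(\tau)+\sigma\rho^k\cos k\varphi,\qquad f(\tau)=(1+\tau^2)^{j/2}P_j\big(\tau/\sqrt{1+\tau^2}\big).$$
Here $f$ is a polynomial of degree $j$ with $j$ simple real zeros. It thus has $j-1$ critical points, and $f$ and $f''$ are non-zero at each of them. The critical points of $G$ are given by
$$f'(\tau)=0,\qquad \sin k\varphi=0,\qquad j\beta\rho^jf(\tau)+k\sigma\rho^k\cos k\varphi=0 .$$
For each $\tau$, exactly $k$ of the $2k$ angles give the two terms of the last equation opposite signs. Each of these angles gives one solution $\rho>0$. The Hessian in $(\tau,\varphi,\rho)$ is diagonal there, with non-zero entries $\beta\rho^jf''$, $-k^2\sigma\rho^k\cos k\varphi$ and $j(j-k)\beta\rho^{j-2}f$. ∎

The next lemma is the familiar Newton polygon argument, as used in Viro's patchworking.

**Lemma 1.4.** *Let $h_j(r,u)=r^jf_j(u)$ for $j_0\le j\le k$, where $r>0$ and the $f_j$ are smooth functions on a manifold. Suppose that $h_j+h_{j+1}$ has $N_j$ non-degenerate critical points. For small $\delta>0$, the function $\sum_j\delta^{j(j-1)/2}h_j$ has at least $\sum_{j<k}N_j$ of them.*

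*Proof.* Substitute $r=\delta^{-j}r'$. The term $h_l$ then carries $\delta$ to the power $l(l-1)/2-jl$, which is smallest exactly at $l=j$ and $l=j+1$. After division by this power, the sum tends to $h_j+h_{j+1}$ in $C^2_{\rm loc}$, and Lemma 1.1 applies. Points obtained from different $j$ lie at different scales, so they are distinct. ∎

## 2. The flat limit at a single scale

### 2.1 Equal charges

**Theorem 2.1.** *There is $c>0$ such that $\mathcal N_1(n)\ge cn^{3/2}$ for all large $n$.*

*Proof.* For $2\le j\le k$, let $h_j=Z_j$ if $j$ is even and $h_j=S_j$ if $j$ is odd. By Lemma 1.3, $h_j+h_{j+1}$ has at least $j^2-1$ non-degenerate critical points away from the origin. Lemma 1.4 gives a polynomial $p\in H_2\oplus\dots\oplus H_k$ with $k^3/3-O(k^2)$ of them.

By [5], there is an absolute constant $C$ such that for every $n\ge Ck^2$ there is a spherical $2k$-design with $n$ points. These are points $\omega_1,\dots,\omega_n\in S^2$ whose average reproduces the spherical mean of every polynomial of degree at most $2k$. If some of them coincide, we separate them at the end by Lemma 1.1.

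Place unit charges at $r_i\omega_i$. Then
$$[V]_l=\sum_ir_i^{-l-1}Z_l^{\omega_i},\qquad Z_l^\omega(x)=|x|^lP_l(\omega\cdot x/|x|).$$
The map $r\mapsto([V]_1,\dots,[V]_k)$ vanishes at $r=(1,\dots,1)$. We claim that its differential there is onto. For the uniform probability measure on $S^2$ and $f\in H_l$, we have $\langle f,Z_l^\omega\rangle=f(\omega)/(2l+1)$. If $(f_1,\dots,f_k)$ is orthogonal to the image, then $g=\sum_l\frac{l+1}{2l+1}f_l$ vanishes at every $\omega_i$. The design property gives $\int g^2=0$, so all the $f_l$ are zero.

Consequently, for a small fixed $\eta>0$ and every $\varepsilon\le1$, radii close to 1 realise the Taylor polynomial $V(0)+\eta\varepsilon^kp(x/\varepsilon)$. Lemmas 1.2 and 1.1 give $k^3/3-O(k^2)$ equilibria. Take $k=\lfloor\sqrt{n/C}\rfloor$. ∎

### 2.2 Other kernels and dimensions

Let $\mathcal N_{d,\alpha}(n)$ be the largest number of non-degenerate critical points of $\sum_{i\le n}q_i|x-a_i|^{-\alpha}$ in $\mathbb R^d$, over all real charges and all positions.

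**Theorem 2.2.** *Let $d\ge3$ and $\alpha>0$. There is $c=c(d,\alpha)>0$ such that $\mathcal N_{d,\alpha}(n)\ge cn^d$ for all large $n$. If $\alpha$ is an even integer, then also $\mathcal N_{d,\alpha}(n)\le((\alpha+2)n)^d$.*

*Proof.* See Appendix A. ∎

**Remark.** The Newtonian kernel has $\alpha=d-2$, so its order of growth is exactly $n^d$ in every even dimension $d\ge4$. The upper bound is Bézout's, and bounds of this kind appear in [12].

## 3. The flat limit at many scales

From now on $k\ge3$ is odd, and $E_k=\operatorname{span}(Z_2,Z_4,\dots,Z_{k-1})$.

**Definition 3.1 (core).** A *$k$-core* is a continuous family of configurations $\mathcal C(h)$, indexed by $h$ in a neighbourhood of $0$ in $E_k$, whose potentials satisfy
$$V_{\mathcal C(h)}=V_{\mathcal C(h)}(0)+h+\sigma S_k+O(|x|^{k+1})$$
for a constant $\sigma\neq0$. The core is *positive* if all its configurations are.

The basic ingredient is a regular $k$-gon of unit charges in the plane $z=0$, centred at the origin, with a vertex at $\varphi=0$. By (1), $\mu_{l,m}=0$ unless $k$ divides $m$. Moreover $\mu_{l,0}=0$ for odd $l$, and $\mu_{k,k}>0$. Its potential is therefore
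$$\text{const}+g_0+\sigma_0S_k+O(|x|^{k+1}),\qquad g_0\in E_k,\quad\sigma_0\ne0.\tag{2}$$

Theorem 4.1 below shows that a $k$-core with $n_0$ charges yields, for every $n\ge n_0$, a configuration of $n$ charges with at least
$$(n-n_0-1)\,k(k-1)\tag{3}$$
non-degenerate equilibria. This configuration is positive if the core is. The whole problem is thus to make $n_0$ small.

### 3.1 Charges of both signs

**Corollary 3.2.** *For odd $k\ge3$ and $n\ge2k$, we have $\mathcal N(n)\ge(n-2k)k(k-1)$. In particular, $\mathcal N(n)\ge n^3/27-O(n^2)$.*

*Proof.* To the polygon, add a charge $q_c$ at each of the two points $\pm ce$, for $c=1,\dots,(k-1)/2$. These pairs contribute nothing in odd degrees, and $2\sum_cq_cc^{-l-1}Z_l$ in even degree $l$. The matrix $(c^{-l-1})$, with $l=2,4,\dots,k-1$, is an invertible Vandermonde matrix up to scaling. So we can choose the $q_c$, affinely in $h$, to contribute $h-g_0$.

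This is a $k$-core with $2k-1$ charges. Apply (3), and take $k$ within distance 1 of $n/3$. ∎

**Example.** Take $k=9$ and add five pairs as in Theorem 4.1. A regular nonagon and 18 charges on its axis then have at least 720 equilibria. Maxwell's bound for 27 charges is 676.

### 3.2 Positive charges

Positive cores are more expensive, because axial charges can no longer cancel each other in even degrees. Theorem 4.2 shows that about $k^2/6$ charges suffice.

**Corollary 3.3.** $\liminf_{n\to\infty}\mathcal N_+(n)/n^2\ge 3/2$.

*Proof.* Fix $Q$. Choose $k=Qs-1$, with $s$ a multiple of 4, such that $k=\sqrt{3n}+O(Q)$. For large $n$, Theorem 4.2 gives a positive core with $n_0\le(\frac12+O(1/Q)+o(1))n$. The bound (3) is then at least $(\frac32-O(1/Q)-o(1))n^2$. Let $n\to\infty$, and then $Q\to\infty$. ∎

## 4. Two general theorems

### 4.1 Adding pairs of charges

**Theorem 4.1.** *Suppose that there is a $k$-core with $n_0$ charges. For every $L\ge0$, there is a configuration of $n_0+2L$ charges with at least $2Lk(k-1)$ non-degenerate equilibria. If the core is positive, so is this configuration.*

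*Proof.* It suffices to prove the following inductive step. If $\mathcal C$ is a $k$-core and $\mathcal C(0)$ has $N$ non-degenerate equilibria, then there is a $k$-core $\mathcal C'$, with two more positive charges, such that $\mathcal C'(0)$ has at least $N+2k(k-1)$. Note that the origin is not among the $N$ equilibria, since the Hessian vanishes there.

*The limiting function.* Put
$$T(y)=\frac1{|y-e|}+\frac1{|y+e|}-2(Z_0+Z_2+\dots+Z_{k-1})(y),\qquad G_\lambda=\sigma S_k+\lambda T .$$
Near the origin, $T=2Z_{k+1}+O(|y|^{k+3})$. At infinity, the dominant term of $T$ is $-2Z_{k-1}$. Hence, as $\lambda\to+\infty$,
$$\lambda^kG_\lambda(y/\lambda)\to\sigma S_k+2Z_{k+1},\qquad\lambda^{-k}G_\lambda(\lambda y)\to\sigma S_k-2Z_{k-1}$$
in $C^2_{\rm loc}(\mathbb R^3\setminus\{0\})$.

By Lemma 1.3, these two limits have $k^2$ and $k(k-2)$ non-degenerate critical points off the axis. We may therefore fix $\lambda>0$ such that $G_\lambda$ has at least $2k(k-1)$ non-degenerate critical points off the axis.

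*The new core.* Place a charge $\lambda\varepsilon^{k+1}$ at each of the points $\pm\varepsilon e$. Since $k$ is odd, the potential of this pair is
$$\text{const}+g_\varepsilon+O(|x|^{k+1}),\qquad g_\varepsilon=2\lambda\sum_{l=2,4,\dots,k-1}\varepsilon^{k-l}Z_l\in E_k .$$
We have $g_\varepsilon\to0$. So for small $\varepsilon$ we may define $\mathcal C'(h)$ as the union of $\mathcal C(h-g_\varepsilon)$ and the pair. This is a $k$-core with the same $\sigma$, and it is positive if $\mathcal C$ is. Write $V_\varepsilon$ for the potential of $\mathcal C'(0)$.

*Counting.* Away from the origin and the charges of $\mathcal C(0)$, we have $V_\varepsilon\to V_{\mathcal C(0)}$ in $C^2_{\rm loc}$. The $N$ old equilibria therefore persist.

Next, apply Lemma 1.2 to $\mathcal C(-g_\varepsilon)$, with $p=\sigma S_k-2\lambda(Z_2+\dots+Z_{k-1})$, and add the pair. For suitable constants $c_\varepsilon$, we obtain
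$$\varepsilon^{-k}\big(V_\varepsilon(\varepsilon y)-c_\varepsilon\big)\to G_\lambda(y)\quad\text{in }C^2_{\rm loc}(\mathbb R^3\setminus\{\pm e\}).$$
Lemma 1.1 gives $2k(k-1)$ non-degenerate equilibria at distance $O(\varepsilon)$ from the origin. For small $\varepsilon$ they are distinct from the old ones. ∎

The bound (3) follows by taking $L=\lfloor(n-n_0)/2\rfloor$ and using monotonicity in $n$.

### 4.2 Positive cores with few charges

**Theorem 4.2.** *There is an absolute constant $C$ with the following property. For every integer $Q\ge1$ and every sufficiently large multiple $s$ of 4, there is a positive $k$-core with $k=Qs-1$ and at most $(\frac16+\frac CQ)k^2$ charges.*

*Proof.* See Appendix B. ∎

**Remark.** The case $Q=1$ uses only Gauss quadrature, and already gives quadratic growth for positive charges. To pass Maxwell's bound with (3), however, we need a constant below $1/4$.

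The constant $1/6$ has a simple origin. For a configuration that is symmetric about the plane $z=0$, there are about $k^2/2$ coefficients to control. We place almost all the charges in that plane, where each has three free parameters, and we use all three.

## 5. To conclude

Maxwell's inequality fails for all sufficiently large $n$, even when the charges are positive and can be read as gravitating masses. With signs allowed, no quadratic bound holds at all. In both cases, a core of order $k$ is paid for once, and each further charge adds about $k^2$ equilibria. Signs permit $k$ of order $n$, whereas our positive cores have $k$ of order $\sqrt n$.

The main remaining problem is a polynomial upper bound in $\mathbb R^3$. Theorem 2.2 suggests that $\mathcal N(n)$ has order $n^3$. We do not know whether $\mathcal N_+(n)$ is $O(n^2)$, or whether $\mathcal N_1(n)$ is $O(n^{3/2})$.

## Appendix A. Proof of Theorem 2.2

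*Lower bound.* Write $r=|x|$ and $u_i=x_i/r$, and let $C_l$ be the Gegenbauer polynomial of degree $l$ and parameter $\alpha/2$. If $e_i$ is the $i$-th basis vector and $b>r$, then
$$|x-be_i|^{-\alpha}=\sum_{l\ge0}b^{-\alpha-l}\,r^lC_l(u_i).$$
Place charges at the points $be_i$, for $1\le b\le k$ and $1\le i\le d-1$. The matrix $(b^{-\alpha-l})_{1\le l,b\le k}$ is invertible.

Let $p$ be any linear combination of the polynomials $r^lC_l(u_i)$, with $1\le l\le k$ and $i\le d-1$. Then bounded charges realise the Taylor polynomial $\text{const}+\varepsilon^kp(x/\varepsilon)$. By Lemmas 1.2 and 1.1, it suffices to find such a $p$ with at least $ck^d$ non-degenerate critical points. Here and below, $c>0$ depends only on $d$ and $\alpha$.

Let $I=(-d^{-1/2},d^{-1/2})$. Then $(r,u_1,\dots,u_{d-1})\in(0,\infty)\times I^{d-1}$ are coordinates on an open subset of $\{x_d>0\}$. The zeros of $C_l$ are real and simple, and for large $l$ at least $cl$ of them lie in $I$ [11, Theorem 8.9.1]. So for $l\ge l_0$, the polynomial $C_l$ has at least $cl$ non-degenerate critical points in $I$ with a positive value, and at least $cl$ with a negative value.

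For $l_0\le j\le k$, put $h_j=r^jC_j(u_1)$ if $j$ is even, and $h_j=r^jC_j(u_2)$ if $j$ is odd. Choose critical points $t$ of $C_j$ and $t'$ of $C_{j+1}$ in $I$ whose values have opposite signs. The equation
$$jC_j(t)+(j+1)\,r\,C_{j+1}(t')=0$$
has one solution $r>0$. This gives a critical point of $h_j+h_{j+1}$ in the variables $(r,u_1,u_2)$, with a diagonal and invertible Hessian. There are at least $cj^2$ such points. Lemma 1.4 gives a combination $p_0(r,u_1,u_2)$ with at least $ck^3$ non-degenerate critical points.

Finally, let
$$p=p_0+\eta\,r^k\sum_{i=3}^{d-1}C_k(u_i).$$
Fix each $u_i$, $i\ge3$, at a critical point of $C_k$ in $I$. For small $\eta>0$, the critical points of $p_0$ persist in the remaining three variables. The Hessian is block diagonal, and its entries for $i\ge3$ are $\eta r^kC_k''(u_i)\ne0$. This gives $ck^3\cdot k^{d-3}$ points. Take $k=\lfloor n/(d-1)\rfloor$.

*Upper bound.* If $\alpha$ is even, multiply the gradient by $\prod_i|x-a_i|^{\alpha+2}$. We obtain $d$ polynomials of degree at most $(\alpha+2)(n-1)+1$. Every non-degenerate critical point is a simple common zero of these polynomials, so Bézout's theorem applies. ∎

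## Appendix B. Proof of Theorem 4.2

### B.1 Flexible families

Fix $Q$, and let $s\ge8$ be a multiple of 4. Call a configuration *symmetric* if it is invariant under $z\mapsto-z$ and under the rotation by $2\pi/s$ about the $z$-axis. For such a configuration, $\mu_{l,m}=0$ unless $l$ is even and $s$ divides $m$. Let $I_l\subset H_l$ be the subspace defined by these conditions. A *ring* is an orbit of the rotation, consisting of $s$ equal charges.

For even $D$, a smooth family of positive symmetric configurations is *flexible up to degree $D$* if the map from its parameters to
$$([V]_2,[V]_4,\dots,[V]_D)\in I_2\oplus I_4\oplus\dots\oplus I_D$$
has a zero at which its differential is onto.

A family that is flexible up to degree $k-1$ gives a positive $k$-core with $k$ more charges. Indeed, add the polygon (2), at a radius not used by the family, with its charges multiplied by a small $\eta>0$. Using a local right inverse of the map above, set the components of degree $2,4,\dots,k-1$ of the family equal to those of $h-\eta g_0$. The family has no odd components, so the total is $\text{const}+h+\eta\sigma_0S_k+O(|x|^{k+1})$.

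To begin, let $t_1,\dots,t_s$ be the Gauss–Legendre nodes. Put a ring on the unit sphere at each height $t_i$, with total charge $w_i$, where opposite heights carry equal charges. For $l<s$ we have $[V]_l=\sum_iw_iP_l(t_i)\,Z_l$. At the Gauss weights, which are positive, this vanishes for $1\le l<s$.

An even polynomial of degree at most $s-2$ that vanishes at all $s$ nodes is zero, so the differential in the weights is onto. This family has $s^2$ charges and is flexible up to degree $s-2$.

**Proposition B.1.** *Let $1\le B\le Q-1$ and $M=\lceil(B+1)/3\rceil$. If $s$ is large enough in terms of $Q$, any family flexible up to degree $Bs-2$ extends to a family flexible up to degree $(B+1)s-2$, with*
$$(s/4+1)(4Ms+6s+6)$$
*additional charges.*

This proves the theorem. Since $4M\le4B/3+4$, applying the proposition for $B=1,\dots,Q-1$ uses $Q^2s^2/6+O(Qs^2)$ charges in all when $s\ge Q$. The resulting family is flexible up to degree $Qs-2=k-1$.

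We now prove the proposition. Note that $B\le3M-1$.

### B.2 A technical lemma

The following lemma lets one set of nodes serve two degrees, in the spirit of the simultaneous quadrature rules of [4]. Consider parameters
$$v=\big(\psi_\nu,w^{(0)}_\nu,w^{(1)}_\nu\big)_{0\le\nu<4M}$$
with positive weights. Put $w^{(2)}_\nu=(w^{(1)}_\nu)^2/w^{(0)}_\nu$, and for $i=0,1,2$ define
$$F_i(v)=\Big(\sum_\nu w^{(i)}_\nu e^{-\mathrm ip\psi_\nu}\Big)_{1\le p\le B}\in\mathbb C^B .$$
Let $v_*$ be the point
$$\psi_\nu=\frac{2\pi\nu}{4M},\qquad w_\nu^{(1)}=1,\qquad w^{(0)}_\nu=\begin{cases}2,&\nu\equiv0,1\pmod 4,\\ 1/2,&\nu\equiv2,3\pmod 4.\end{cases}$$

**Lemma B.2.** *We have $F_0(v_*)+F_2(v_*)=0$ and $F_1(v_*)=0$. The differential of $(F_0,F_1)$ at $v_*$ is onto.*

*Proof.* At $v_*$, the weights $w^{(0)}+w^{(2)}=5/2$ and $w^{(1)}=1$ are constant. Since $B<4M$, the first claim follows.

If the differential is not onto, there are trigonometric polynomials $f,g$ of degree at most $B$, not both zero, such that $\sum_\nu\big(w^{(0)}_\nu f(\psi_\nu)+w^{(1)}_\nu g(\psi_\nu)\big)$ is stationary at $v_*$. This means that
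$$f(\psi_\nu)=g(\psi_\nu)=0,\qquad w^{(0)}_\nu f'(\psi_\nu)+g'(\psi_\nu)=0\qquad\text{for all }\nu.$$
Put $\zeta=e^{\mathrm i\psi}$. The first conditions give $f=(\zeta^{4M}-1)a$ and $g=(\zeta^{4M}-1)b$, where $a$ and $b$ are Laurent polynomials with exponents in $[-B,B-4M]\subset(-3M,-M)$.

At the nodes, $w^{(0)}_\nu$ coincides with
$$W=\tfrac54+\gamma\zeta^M+\bar\gamma\zeta^{-M},\qquad\gamma=\tfrac38(1-\mathrm i).$$
The last condition says that $Wa+b$ vanishes at all $4M$-th roots of unity. Its exponents lie in $(-4M,0)$, so it vanishes identically.

Hence the exponents of $Wa$ also lie in $(-3M,-M)$. If $a\ne0$, the largest exponent of $a$ must be below $-2M$ and its smallest exponent above $-2M$, which is impossible. So $a=b=0$, a contradiction. ∎

These maps depend on $B$ but not on $s$. The inverse function theorem therefore gives constants $K\ge1$ and $\delta>0$, independent of $s$, with the following property. Whenever $|v-v_*|+|\xi|\le\delta$, with $\xi\in\mathbb C^{2B}$, there is $v'$ such that
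$$\big(F_0(v')+F_2(v),\,F_1(v')\big)=\xi,\qquad|v'-v_*|\le K\big(|v-v_*|+|\xi|\big),\tag{4}$$
and $d(F_0,F_1)$ is onto at $v'$.

### B.3 Cells

For even $j\ge s-4$, a *cell of degree $j$* has parameters $v$ near $v_*$ and $\beta_1,\beta_2,\beta_3>0$. It consists of the following charges.

1. For each $\nu$, a ring in the plane $z=0$ through the angle $\psi_\nu/s$. Its radius $r_\nu$ and total charge $q_\nu$ are determined by $q_\nu r_\nu^{-j-1}=w^{(0)}_\nu$ and $q_\nu r_\nu^{-j-3}=w^{(1)}_\nu$.
2. For $c=1,2,3$, two rings through $\varphi=0$ on the sphere of radius $c$, at colatitudes $\theta_j=4/j$ and $\pi-\theta_j$. Together they carry the charge $c^{j+1}$.
3. For $c=1,2,3$, two equal charges at $\pm ce$, which together carry the charge $\beta_cc^{j+1}$.

A cell is positive and symmetric, and it has $4Ms+6s+6$ charges.

Let $l=j+2i$ with $i\in\{0,1,2\}$. Formula (1) gives
$$\mu_{l,0}=P_l(0)\sum_\nu w^{(i)}_\nu+\sum_{c=1}^3c^{-2i}\big(\beta_c+P_l(\cos\theta_j)\big).\tag{5}$$
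As $j\to\infty$, we have $P_l(0)\to0$. By the Mehler–Heine formula [11, Theorem 8.1.1], $P_l(\cos\theta_j)\to J_0(4)<0$. The $3\times3$ matrix $(c^{-2i})$ is invertible. So for large $s$, and every $v$ near $v_*$, there is a **positive** $\beta=\beta(v)$ that makes all three numbers (5) vanish.

Suppose also that $Bs\le l<(B+1)s$. The other coordinates of $I_l$ are then $\mu_{l,ps}$ for $1\le p\le B$, and (1) gives
$$\frac{\mu_{l,ps}}{L_{l,ps}(\pi/2)}=F_i(v)_p+\xi_{l,p},\qquad\xi_{l,p}=\frac{L_{l,ps}(\theta_j)}{L_{l,ps}(\pi/2)}\sum_{c=1}^3c^{-2i}.\tag{6}$$

The errors $\xi_{l,p}$ do not depend on the parameters, and they are very small. When $l-m$ is even, the coefficient of $t^m$ in $P_l$ is a non-zero integer multiple of $2^{-l}$. Hence $|P_l^{(m)}(0)|\ge m!\,2^{-l}$. Laplace's integral gives $|P_l|\le5^l$ on the complex disc of radius 2, so Cauchy's estimate gives $|P_l^{(m)}|\le m!\,5^l$ on $[-1,1]$. Since $j\ge s/2$,
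$$|\xi_{l,p}|\le3\cdot10^l(4/j)^{ps}\le3\cdot10^{Qs}(8/s)^s.\tag{7}$$
This tends to zero faster than any exponential in $s$.

### B.4 Proof of Proposition B.1

For $0\le t\le s/4$, take a cell of degree $j_t=Bs+4(t-1)$, with parameters $u_t=(v_t,\beta^{(t)})$. Let $W_t$ be its potential. The degrees $j_t$ and $j_t+2$, for $t\ge1$, are exactly the even degrees in $[Bs,(B+1)s)$.

*The limiting system.* We first solve
$$[W_t]_{j_t}+[W_{t-1}]_{j_t}=0,\qquad[W_t]_{j_t+2}=0\qquad(1\le t\le s/4).\tag{8}$$
Taking $\beta^{(t)}=\beta(v_t)$ for all $t\ge0$ settles the coordinates with $m=0$.

We have $j_t=j_{t-1}+4$. By (6), the remaining equations thus have the form (4), with $v=v_{t-1}$ and $v'=v_t$. By (7), their right-hand sides are bounded by some $\eta_s$ that decays faster than any exponential in $s$.

Start from $v_0=v_*$ and solve successively. By induction,
$$|v_t-v_*|\le(2K)^t\eta_s\le(2K)^{s/4}\eta_s .$$
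The right-hand side tends to zero as $s\to\infty$. So for large $s$, every step stays in the range where (4) applies and $\beta(v_t)$ is positive.

At this solution, the differential of the left-hand sides of (8) is onto. Indeed, it is block triangular in $t$. Within each diagonal block, the coordinates with $m\ne0$ depend only on $v_t$, and they are controlled by Lemma B.2. Those with $m=0$ are controlled by $\beta^{(t)}$, through (5).

*Separating the scales.* Now fix $s$. Multiply the positions in cell $t$ by $\varepsilon^{t+1}$. Multiply its charges by the power of $\varepsilon$ for which $[W_t]_l$ acquires the factor $\varepsilon^{E_t(l)}$, where
$$E_t(l)=(Bs-1-l)+\sum_{i=1}^t(j_i-l).$$
This is possible because $E_t$ is affine in $l$ with slope $-(t+1)$. Add the rescaled cells to the given family. For small $\varepsilon$, all positions are distinct.

Since $E_t(l)-E_{t-1}(l)=j_t-l$, the dominant terms are as follows.

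- For $l\le Bs-2$, we have $E_t(l)\ge E_0(l)\ge1$ for all $t$. The given family dominates.
- For $l=j_t$ with $t\ge1$, the smallest exponent is negative and is attained exactly by cells $t-1$ and $t$.
- For $l=j_t+2$ with $t\ge1$, the smallest exponent is negative and is attained by cell $t$ alone.

Divide each component of the total potential, in even degrees $2\le l\le(B+1)s-2$, by its dominant power of $\varepsilon$. As $\varepsilon\to0$, the resulting map of all the parameters converges in $C^1$. Its limit is the product of the map of the given family and the map defined by the left-hand sides of (8).

This limit has a zero at which its differential is onto. By Lemma 1.1, the same is true for small $\varepsilon>0$. The extended family is therefore flexible up to degree $(B+1)s-2$. ∎
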